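# The Asymptotic Spectral Gap of Expanding Semiflows on Branched Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Butterley showed that the Laplace transform of the transfer operators of an expanding semiflow on a branched surface extends meromorphically to $\Re z>-\lambda$, where $\lambda$ is the least rate of expansion. We determine how far to the left the poles remain finite in number. After almost every smooth time change the threshold is exactly half the pressure of the doubled potential. The same argument proves, for prevalent roof functions, a conjecture of Faure and Weich on partially expanding maps. We also give an explicit gap, never smaller than $\lambda/2$, for every smooth semiflow whose unstable curves have finite order of contact. Examples show that this second bound is sharp, and that "almost every" cannot be removed from the first result.

## 1. Introduction

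The long-time behaviour of a chaotic flow is encoded in its resonances, the poles of the Laplace transform of its transfer operators. A meromorphic extension of this transform does not by itself give a rate of mixing, since infinitely many poles could approach the imaginary axis. What matters is the *asymptotic gap*: the width of the largest strip to the left of that axis which contains only finitely many poles.

Butterley [Bu] studied $C^2$ expanding semiflows on branched surfaces. These have discontinuities and need not be Markov. His main theorem is a meromorphic extension to $\Re z>-\lambda$ on measures of bounded variation, with no bound on the asymptotic gap. Arguments going back to Dolgopyat [Do] give exponential mixing for such systems under a non-integrability condition [Ob, BE], but not with a sharp rate.

More is known without discontinuities. Tsujii [T1] obtained the gap $\lambda/2$ for generic suspensions of $x\mapsto \ell x$, and treated a different weight by $L^p$ methods in [T2]. The generic hypothesis behind such results is called partial captivity [Fa, AFW, NTW]. Faure and Weich [FW] conjectured that generically the exact answer is half the pressure of the doubled potential. This is what the diagonal approximation predicts, and they justified that approximation up to twice the Ehrenfest time. Gossart [Go] studied flat traces for random roofs, and Naud [Na] found infinitely many resonances in explicit, wider strips. Recently Moy [Mo] reached the half-pressure value at bounded frequencies on random covers of Anosov surfaces.

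We prove both inequalities of the half-pressure formula for almost every smooth time change of any $C^2$ expanding semiflow. The idea is that at frequency $b$ a $C^\infty$-small perturbation can still randomise phases on spatial scales $b^{-o(1)}$. This resolution distinguishes orbits of length $K\log b$ up to $b^{o(1)}$ ambiguities, for every $K$. So the diagonal approximation holds, up to such factors, at every multiple of the Ehrenfest time.

We then turn to individual semiflows. An entropy count shows that finite order of contact of unstable curves implies partial captivity. With a theorem of Gao and Shen [GS], this removes the genericity assumption for analytic suspensions over circle maps. The resulting gap can exceed $\lambda/2$, and we show that it is sharp. Our exceptional examples have piecewise affine roofs. We do not decide whether a non-integrable analytic roof on the circle can be exceptional.

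## 2. Results

We describe the semiflows of [Bu] in flow boxes, obtained by cutting the surface along finitely many transversal arcs, and we take this description as the definition.

Let $I\subset[0,1]$ be a finite union of compact intervals. Let $I_\alpha\subset I$, $\alpha\in\mathcal A$, be finitely many disjoint open intervals covering all but finitely many points of $I$. The return map $f:\bigcup I_\alpha\to I$ and the return time $\tau$ are $C^2$ up to the ends of each $I_\alpha$, with $\inf|f'|>1$ and $\inf\tau>0$. (If only an iterate $f^m$ expands, refine the partition and use the length element $\sum_{j<m}|(f^j)'|\,dx$.) The semiflow $\Phi^t$ moves upwards with unit speed on
$$\Omega=\{(x,u):x\in I,\ 0\le u<\tau(x)\},\qquad (x,\tau(x))\sim(fx,0).$$
Let $\mathfrak D$ be the space of measures on $\Omega$ whose density, extended by zero, has bounded variation on $\mathbb R^2$. Put
$$\mathcal P(z)=\int_0^\infty e^{-zt}\Phi^t_*\,dt.$$
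Throughout we write $z=a+ib$.

A word $w=\alpha_1\dots\alpha_n$ is *admissible* if the open interval $I_w=\{y:f^{j-1}y\in I_{\alpha_j},\ 1\le j\le n\}$, called an $n$-cylinder, is nonempty. Sums over words run over admissible words. Put $K_w=f^nI_w$, let $\psi_w:K_w\to I_w$ be the inverse of $f^n$, and let $\tau_w=\sum_{j<n}\tau\circ f^j\circ\psi_w$.

Let $(\Sigma,\sigma)$ be the two-sided subshift of sequences all of whose subwords are admissible. The future $\omega^+=(\omega_j)_{j\ge0}$ of $\omega\in\Sigma$ determines a point $x(\omega)\in\overline{I_{\omega_0}}$. Thus $\tau$ and $f'$ become continuous functions on $\Sigma$. For an invariant probability $\nu$ put
$$\bar\tau=\int\tau\,d\nu,\qquad \chi=\frac1{\bar\tau}\int\log|f'|\,d\nu,\qquad h=\frac{h_\nu(\sigma)}{\bar\tau}.$$
Taking infima over all $\nu$, define
$$\lambda=\inf\chi,\qquad \gamma_*=\inf\left(\chi-\tfrac h2\right),\qquad \gamma_0=\inf\max\left\{\tfrac\chi2,\ \chi-h\right\}.$$
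Here $\lambda$ is the optimal expansion constant in [Bu], and $-\gamma_*$ is half the pressure of minus twice the expansion rate. Ruelle's inequality $h\le\chi$ gives $\lambda/2\le\gamma_0\le\gamma_*\le\lambda$. The asymptotic gap is
$$\gamma=\sup\{\beta\le\lambda:\ \mathcal P\text{ has finitely many poles in }\Re z>-\beta\}.$$

It is useful to allow a general *weight* $G$. This is a function which on each $I_\alpha$ is either identically zero, or positive and $C^1$ on the closure. Statements about the semiflow always use $G=1/|f'|$. On $BV(I)$ define
$$\mathcal L_zg(x)=\sum_{fy=x}G(y)e^{-z\tau(y)}g(y).$$
Then
$$\mathcal L_z^ng=\sum_{|w|=n}1_{K_w}\,e_w\cdot g\circ\psi_w,\qquad e_w=e^{-z\tau_w}\prod_{j<n}G\circ f^j\circ\psi_w .$$
Put $E_w(a)=\sup_{K_w}|e_w|$, which is non-increasing in $a$, and
$$D_n(a)=\sum_{|w|=n}E_w(a)^2,\qquad r_2(a)=\lim D_n(a)^{1/2n},\qquad r_\infty(a)=\lim\max_{|w|=n}E_w(a)^{1/n}.$$
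Thus $2\log r_2(a)$ is the pressure of $2(\log G-a\tau)$. For $G=1/|f'|$ the variational principle shows that
$$\log r_2(-\beta)\text{ has the sign of }\beta-\gamma_*,\qquad \log r_\infty(-\beta)\text{ has the sign of }\beta-\lambda. \tag{2.1}$$
The essential spectral radius of $\mathcal L_z$ is at most $r_\infty(a)$; see [BK] or [Ba, §3.2].

**Lemma 2.1.** *The function $\mathcal P(z):\mathfrak D\to\mathfrak D$ is meromorphic in $\Re z>-\lambda$. Its poles are the points where $\mathcal L_z$ has eigenvalue $1$, and they lie in $\Re z\le0$. On vertical strips,*
$$\|\mathcal P(z)\|_{\mathfrak D}\le C(1+|z|)\big(1+\|(1-\mathcal L_z)^{-1}\|_{BV}\big).$$

*Proof.* Identify $\mu$ with its density and let $\mathcal B_z\mu(x)=\int_0^{\tau(x)}e^{zu}\mu(x,u)\,du$. Sorting backward orbits by their number of returns gives, for large $a$,
$$\mathcal P(z)\mu(x,u)=\int_0^ue^{-zt}\mu(x,u-t)\,dt+e^{-zu}\sum_{n\ge1}\mathcal L_z^n\mathcal B_z\mu(x).$$
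The first term, the map $\mathcal B_z:\mathfrak D\to BV$, and the map $g\mapsto e^{-zu}g(x)$ from $BV$ to $\mathfrak D$ are entire. On strips their norms are $O(1)$, $O(1)$ and $O(1+|z|)$. By (2.1) and the analytic Fredholm theorem, $(1-\mathcal L_z)^{-1}$ is meromorphic in $\Re z>-\lambda$. This gives the extension and the bound.

If $\mathcal L_zg=g\ne0$, then $\mu=e^{-zu}g(x)$ satisfies $\Phi^t_*\mu=e^{zt}\mu$. So $z$ is a pole, and $a\le0$ because $\Phi^t_*$ does not increase total variation. ∎

We now say what "almost every" means. Fix a $C^\infty$ function $0\le\phi\le1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. For $k\ge1$ and $0\le j<2^k$ let $\phi_{k,j}(x)=\sum_{l\in\mathbb Z}\phi(2^k(x+l)-j)$. Given **any** pair $(f,\tau_0)$ as above and any $\epsilon>0$, the *random roof* is
$$\tau=\tau_0+\sum_{k\ge1}\epsilon_k\sum_j\xi_{k,j}\,\phi_{k,j},\qquad \epsilon_k=\epsilon e^{-k^2}. \tag{2.2}$$
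The $\xi_{k,j}$ are independent, with a common density in $C^\infty(\mathbb R)$ supported in $[0,1]$.

This is a smooth time change, and the perturbation ranges in a compact subset of $C^\infty(\mathbb R/\mathbb Z)$. An almost sure property is therefore prevalent, and in particular dense, among $C^r$ roofs for each $2\le r\le\infty$. Quantities such as $\gamma_*$ and $r_2$ always refer to the perturbed roof.

**Proposition 2.2.** *For any weight, the following holds almost surely. For all $\beta\ge0$ and $\rho>r_2(-\beta)$ there is $b_0$ such that*
$$\|\mathcal L_z^N\|_{BV}\le|b|^4\rho^N\qquad(N\ge0,\ -\beta\le a\le1,\ |b|\ge b_0).$$

This is proved in Section 4. To produce poles we use periodic orbits. Let $o$ range over the pairs $(N_o,\omega)$ with $N_o\ge1$, $\omega\in\Sigma$ and $\sigma^{N_o}\omega=\omega$. Let $T_o$ be the sum of $\tau$, and $G_o$ the product of $G$, over these $N_o$ steps. For small $\zeta$ put
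$$d(z,\zeta)=\exp\Big(-\sum_o\frac{\zeta^{N_o}}{N_o}G_oe^{-zT_o}\Big).$$

**Proposition 2.3.** *The following hold for every roof and every weight.*

1. *The function $d$ extends holomorphically to $\{|\zeta|\,r_\infty(a)<1\}$. There $\log|d|\le C(1+b^2)$, with $C$ locally uniform in $(a,\zeta)$.*
2. *If $d(z,\zeta)=0$ in this domain, then $1/\zeta$ is an eigenvalue of $\mathcal L_z$.*
3. *If $r_\infty(a)<r_2(a)$, then $\limsup_N\big(\sum_{N_o=N}G_o^2e^{-2aT_o}\big)^{1/N}\ge r_2(a)^2$.*

**Proposition 2.4.** *For $t\in\mathbb N$ let $Z_t(b)=\sum_oc_oe^{-ibT_o}$ and $\Delta_t=\sum_oc_o^2$, where either*
$$\text{(i) } c_o=N_o^{-1}T_o\,\phi(T_o-t)\,G_o\qquad\text{or}\qquad\text{(ii) } c_o=1_{\{N_o=t\}}G_o .$$
*For the random roof, almost surely, for every rational $\eta>0$,*
$$\limsup_{t\to\infty}\frac1t\log\max_{e^{\eta t/2}\le b\le e^{\eta t}}|Z_t(b)|^2\ \ge\ \limsup_{t\to\infty}\frac1t\log\Delta_t .$$

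These are proved in Sections 5 and 6. Together the three propositions give the main result.

**Theorem 1.** *Start from any $C^2$ expanding semiflow and take the random roof (2.2). Then almost surely*
$$\gamma=\gamma_*=\inf_\nu\left(\chi(\nu)-\tfrac12h(\nu)\right).$$
*Moreover, for each $\beta<\gamma_*$, the norm $\|\mathcal P(z)\|_{\mathfrak D}$ is polynomially bounded on $-\beta\le a\le1$ as $|b|\to\infty$.*

*Proof.* If $0\le\beta<\gamma_*$, then (2.1) allows $\rho<1$ in Proposition 2.2. Hence $\|(1-\mathcal L_z)^{-1}\|\le C|b|^4$ for large $|b|$. Lemma 2.1 gives the polynomial bound and $\gamma\ge\gamma_*$.

Suppose that $\gamma>\gamma_*$, so in particular $\gamma_*<\lambda$. We use the sums (i). For $\gamma_*<\beta<\lambda$ we have $r_\infty(-\beta)<1<r_2(-\beta)$. Proposition 2.3(3) then gives $\sum_oG_o^2e^{2\beta T_o}=\infty$, and hence $\sum_te^{2\beta t}\Delta_t=\infty$. Letting $\beta\downarrow\gamma_*$,
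$$\limsup t^{-1}\log\Delta_t\ge-2\gamma_*. \tag{2.3}$$

Write $d(z)=d(z,1)$ and choose $\gamma_*<\beta<\beta'<\gamma$. By Proposition 2.3(2) and Lemma 2.1, $d$ has finitely many zeros in $\Re z\ge-\beta'$. We may assume that none has real part $-\beta$. Fix $A$ so large that the series for $\log d$ converges absolutely on $\Re z\ge A-1$. Apply the Borel–Carathéodory inequality to $\log d$ on the disc of centre $A+ib$ and radius $A+\beta'$. With Proposition 2.3(1) it gives $|d'/d|\le Cb^2$ for $-\beta\le a\le A$ and large $|b|$.

Let $\tilde\phi(s)=\int\phi(u)e^{su}du$. Fourier inversion gives
$$Z_t(b)=\frac1{2\pi i}\int_{\Re s=A}\frac{d'(s)}{d(s)}\,e^{(s-ib)t}\,\tilde\phi(s-ib)\,ds .$$
Move the contour to $\Re s=-\beta$, crossing finitely many poles. Since $\tilde\phi$ decays rapidly on strips,
$$|Z_t(b)|\le Cb^2e^{-\beta t}+C_p\,b^{-p}e^{At}\qquad(b\ge1)$$
for every $p$. For $e^{\eta t/2}\le b\le e^{\eta t}$ and $p$ large, this is $O(e^{(2\eta-\beta)t})$. When $2\eta<\beta-\gamma_*$ this contradicts Proposition 2.4 and (2.3). ∎

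**Theorem 2.** *For any weight $G$ and the random roof, the spectral radius of $\mathcal L_{ib}$ on $BV$ almost surely satisfies*
$$\limsup_{b\to\infty}\ r(\mathcal L_{ib})=r_2(0)=\exp\left(\tfrac12\operatorname{Pr}(2\log G)\right).$$

*Proof.* Proposition 2.2 gives the upper bound. Testing on the functions $1_{I_w}$ shows that $r(\mathcal L_{ib})\ge r_\infty(0)$.

So if the lower bound fails, there is $r$ with $r_\infty(0)<r<r_2(0)$ and $r(\mathcal L_{ib})<r$ for all large $b$. By Proposition 2.3, $\log d(ib,\cdot)$ is then holomorphic on $|\zeta|\le1/r$, vanishes at $0$, and has real part at most $Cb^2$. Its Taylor coefficients are $-Z_t(b)/t$, with $Z_t$ as in (ii). Carathéodory's inequality gives $|Z_t(b)|\le Ctb^2r^t$. For small $\eta$ this contradicts Propositions 2.4 and 2.3(3). ∎

Theorem 2 contains the conjecture of [FW], with "generic" read as "prevalent". To see this, take $G=e^V/|f'|$ on the domain of their open map. On the gaps put $G=0$ and define $f$ by any expanding branches. Their resonances of modulus above $r_\infty(0)$ are the reciprocals of the zeros of $d(ib,\cdot)$, as are the eigenvalues on $BV$. Also $r_\infty(0)<r_2(0)$ unless the repeller is a point, because the equilibrium state has positive entropy.

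We now consider a fixed semiflow for which $f$ and $\tau$ are $C^\infty$ up to the ends of each $I_\alpha$. For $\omega\in\Sigma$ put
$$S_\omega=\lim_{n\to\infty}\tau'_{\omega_{-n}\dots\omega_{-1}}.$$
We extend the branches as in Section 3 to make this a smooth function. Its Taylor series at $x(\omega)$ does not depend on the extension. Geometrically, $-S_\omega$ is the slope of the strong unstable curve selected by the past of $\omega$.

**Definition 2.5.** The semiflow has *finite type* if, for each $\omega\in\Sigma$, there are at most countably many $\omega'\in\Sigma$ with the same future such that $S_\omega-S_{\omega'}$ vanishes to infinite order at $x(\omega)$.

Let $J_w$ be the maximum of $|\psi_w'|$ for the extended branch, and put
$$\mathcal N_n=\sup_{x,y}\#\{w:\ |w|=n,\ x\in K_w,\ |\tau_w'(x)-y|\le J_w\}.$$
Subexponential growth of $\mathcal N_n$ is the partial captivity condition.

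**Proposition 2.6.** *Finite type implies $\mathcal N_n=e^{o(n)}$.*

**Proposition 2.7.** *Suppose $\mathcal N_n=e^{o(n)}$ and $0\le\beta<\gamma_0$. Then $\|(1-\mathcal L_z)^{-1}\|_{BV}\le C|b|$ for $-\beta\le a\le1$ and large $|b|$.*

These are proved in Sections 7 and 8.

**Theorem 3.** *Every semiflow of finite type satisfies $\gamma\ge\gamma_0\ge\lambda/2$, with polynomial bounds on $\mathcal P(z)$ as in Theorem 1 for each $\beta<\gamma_0$. This applies whenever $f$ is an orientation-preserving real analytic expanding circle map and $\tau$ is real analytic and not cohomologous to a constant.*

*Proof.* The first claim follows from Propositions 2.6 and 2.7 and Lemma 2.1. For the second, cut the circle at a fixed point. Gao and Shen [GS, Theorem 1.1] prove under these hypotheses that the analytic functions $\int_0^xS_\omega$ are distinct for distinct pasts. Their derivatives therefore have finite order of contact everywhere. ∎

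In this analytic case $\gamma_0>\lambda/2$ unless $\chi$ is the same for all $\nu$. Indeed, otherwise the measures minimising $\int(\log f'-\lambda\tau)\,d\nu$ have zero entropy, by the Main Theorem of [GS].

**Theorem 4.** *Let $0<\delta<\frac12$ and $\varepsilon>0$. There is a semiflow of finite type, with $f(x)=Mx\bmod1$ and $\tau$ affine on each branch, such that*
$$|\lambda-1|<\varepsilon,\qquad 1-\delta-\varepsilon<\gamma_0\le\gamma<1-\delta+\varepsilon,\qquad \gamma_*>1-\tfrac\delta2-\varepsilon .$$

The construction is in Section 9. So Theorem 3 is sharp across the whole range $[\frac12,1]$ of $\gamma_0/\lambda$, and the formula of Theorem 1 fails for some semiflows of finite type.

The polynomial bounds have the following dynamical consequence.

**Corollary 2.8.** *Let $0<\beta<\gamma_*$ in Theorem 1, or $0<\beta<\gamma_0$ in Theorem 3, and suppose no pole has real part $-\beta$. For $\varphi\in C_c^\infty(0,\infty)$ and $\mu\in\mathfrak D$ let $\mu_\varphi=\int\varphi(s)\Phi^s_*\mu\,ds$ and $\tilde\varphi(z)=\int\varphi(s)e^{zs}ds$. Then*
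$$\Big\|\Phi^t_*\mu_\varphi-\sum_{\Re z_j>-\beta}\operatorname*{Res}_{z=z_j}\ e^{zt}\tilde\varphi(z)\mathcal P(z)\mu\Big\|_{\mathfrak D}\le C_\varphi e^{-\beta t}\|\mu\|_{\mathfrak D},$$
*where the sum runs over finitely many poles $z_j$.*

*Proof.* Fourier inversion gives $\Phi^t_*\mu_\varphi=\frac1{2\pi i}\int_{\Re z=1}e^{zt}\tilde\varphi(z)\mathcal P(z)\mu\,dz$. Move the contour to $\Re z=-\beta$. ∎

## 3. Cylinders and Variation

Extend each $\psi_\alpha$ to a diffeomorphism of $\mathbb R$ with $0<c\le|\psi'_\alpha|\le\kappa<1$, and each $\tau_\alpha$ to a function on $\mathbb R$, keeping their smoothness. This extends $\psi_w$ and $\tau_w$ to all words, through $\psi_{vw}=\psi_v\circ\psi_w$ and $\tau_{vw}=\tau_v\circ\psi_w+\tau_w$.

Fix a compact interval $\hat I\supset[-1,2]$ which each $\psi_\alpha$ maps into itself, and put $J_w=\max_{\hat I}|\psi'_w|$. The usual distortion estimates on $\hat I$ read
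$$|\psi'_w|\ge J_w/C,\qquad|\psi_w^{(l)}|\le C_lJ_w,\qquad|\tau_w^{(l)}|\le C_l . \tag{3.1}$$
They hold for $l=1,2$, and for all $l\ge1$ in the $C^\infty$ case. Constants depend on the word length $n$ only when this is indicated.

**Lemma 3.1.** *Let $\varepsilon,r>0$ and let $F$ be an interval. At most $C_\varepsilon e^{\varepsilon n}(1+|F|/r)$ admissible words of length $n$ satisfy $J_w\ge r$ and $\overline{I_w}\cap F\ne\emptyset$.*

*Proof.* After covering $F$, it suffices to count the words with $I_w\cap F\neq\emptyset$ when $F$ is open of length $r$. Fix $m$ with $2^{1/m}\le e^\varepsilon$.

If $v$ is a prefix of length $j$ of such a word, then $f^j(F\cap I_v)$ is an interval of length at most $Cr/J_v\le C\kappa^{n-j}$. For $n-j$ beyond a constant depending on $m$, this interval is shorter than every $m$-cylinder, so it meets at most two of them. Thus the number of prefixes at most doubles every $m$ letters, apart from a bounded number of final letters. ∎

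For $q\ge1$ let $V_q(g;F)$ be the supremum of $(\sum|g(x_j)-g(x_{j-1})|^q)^{1/q}$ over increasing sequences in $F$. We extend functions by zero, use right-continuous representatives, and write $V_q(g)=V_q(g;\mathbb R)$. For disjoint intervals $F_j$ and $s>0$,
$$\sum_jV_q(g;F_j)^q\le V_q(g)^q,\qquad\|g(\cdot+s)-g\|_q\le s^{1/q}V_q(g). \tag{3.2}$$
The second inequality follows by summing along the progressions $x+s\mathbb Z$ and integrating over $0\le x<s$.

**Lemma 3.2.** *Fix $\beta\ge0$ and $q\ge1$. For each $n$ there is $b_n$ such that, for $-\beta\le a\le1$ and $|b|\ge b_n$,*
$$V_q(\mathcal L_z^ng)\le C\sum_{|w|=n}E_w(-\beta)\,V_q(g;I_w)+C_n|b|^{1/q}\|g\|_q .$$

*Proof.* Write $E_w=E_w(-\beta)$ and $g_w=g\circ\psi_w$. For large $|b|$, cut $K_w$ into intervals $F_j$ of length between $1/|b|$ and $2/|b|$. In any increasing sequence, at most two increments have exactly one end in a given $F_j$. Hence
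$$V_q(1_{K_w}e_wg_w)^q\le C\sum_j\Big(V_q(e_wg_w;F_j)^q+\sup_{F_j}|e_wg_w|^q\Big).$$
We have $|e_w|\le E_w$, $|e_w'|\le C|b|E_w$ and
$$\sup_{F_j}|g_w|\le V_q(g_w;F_j)+|b|^{1/q}\|g_w\|_{L^q(F_j)}.$$
So the sum is at most $CE_w^q\big(V_q(g;I_w)^q+C_n|b|\|g\|_q^q\big)$. Take $q$-th roots and sum over $w$. ∎

## 4. Powers of $\mathcal L_z$ for a Random Roof

In this section we prove Proposition 2.2. The first two observations are used again in Section 6.

Fix $K$, let $B$ be large, and put $k=\lfloor(\log B)^{1/3}\rfloor$. Then
$$\epsilon_k=B^{-o(1)},\qquad \epsilon_k\log B\to0,\qquad\log B=e^{o(k)}.$$
Let $\mathbb E_k$ denote expectation over the variables $\xi_{k,j}$ of level $k$, with all other levels fixed.

A *segment* is a pair $(w,y)$ with $|w|\le K\log B$ and $y\in\overline{I_w}$. Its *trace* consists of the first $|w|$ points of the orbit of $y$, computed with the branches of $w$ and viewed in $\mathbb R/\mathbb Z$. Call two finite sets *close* if their Hausdorff distance is at most $2^{1-k}$. If they are not close, then some $\phi_{k,j}$ equals $1$ at a point of one set and vanishes on the other. None of these notions depends on the roof.

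**Lemma 4.1.** *Let $O$ have at most $2K\log B$ points. Only $B^{o(1)}$ words occur in segments whose trace lies within $2^{1-k}$ of $O$. The bound is uniform in $O$.*

*Proof.* Choose $c>0$ so that every word $v$ of length $m=\lfloor ck\rfloor$ has $J_v\ge2^{-k}$. The neighbourhood of $O$ is covered by $O(\log B)$ intervals of length $2^{2-k}$. By Lemma 3.1 it meets the closures of $e^{o(k)}$ cylinders of length $m$.

Cut $w$ into blocks of length $m$ and a shorter remainder. Each block has $e^{o(k)}$ possibilities. The total is at most $K\log B\cdot|\mathcal A|^m e^{o(k)K(\log B)/m}=B^{o(1)}$. ∎

The second observation is integration by parts against the density of $\xi=\xi_{k,j}$. If $\Theta$ is real and affine in $\xi$, and $A$ is smooth in $\xi$, then for every $p$ and large $B$,
$$|\partial_\xi\Theta|\ge\epsilon_kB^{1/4}\quad\Longrightarrow\quad|\mathbb E_k(Ae^{-i\Theta})|\le C_pB^{-p/8}\max_{l\le p}\sup|\partial_\xi^lA| . \tag{4.1}$$

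**Lemma 4.2.** *Almost surely, for each $K\in\mathbb N$ and all large $B\in2^{\mathbb N}$,*
$$\|\mathcal L_z^Ng\|_1\le B^2D_N(a)^{1/2}\|g\|_{BV}\qquad(1\le N\le K\log B,\ |a|\le K,\ B\le|b|\le2B).$$

*Proof.* We remove the dependence on $g$ by the dyadic device of Rademacher and Menshov. Number the $N$-cylinders from right to left, and put
$$X_N(z)=\sum_{\mathfrak b}\Big\|\sum_{w\in\mathfrak b}1_{K_w}e_w\Big\|_2^2,$$
where $\mathfrak b$ runs over the dyadic blocks of indices, of all sizes. Each word lies in $O(N)$ blocks.

A half-line $(y,\infty)$ meets $I$ in $O(N)$ disjoint blocks and part of one cylinder. Since $g=\int1_{(y,\infty)}\,dg(y)$, we get
$$\|\mathcal L_z^Ng\|_1\le C\big((NX_N(z))^{1/2}+D_N(a)^{1/2}\big)\|g\|_{BV}. \tag{4.2}$$

Let $E_w^0$ and $D_N^0$ be the values of $E_w(a)$ and $D_N(a)$ when the variables of level $k$ are set to zero. Since $N\epsilon_k\to0$, they are comparable to the true values. Suppose $|a|\le K+1$ and $|b|\ge B/2$, and fix $x$. For $x\in K_w\cap K_{w'}$ compare the traces of $(w,\psi_wx)$ and $(w',\psi_{w'}x)$.

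If the traces are not close, then $b(\tau_w-\tau_{w'})(x)$ has derivative at least $\epsilon_k|b|$ in modulus in some $\xi_{k,j}$. By (4.1), $|\mathbb E_k(e_w\bar e_{w'})(x)|\le C_pB^{-p}E^0_wE^0_{w'}$ for every $p$. There are only $B^{O(1)}$ words, so these pairs contribute $O(D_N^0)$ in total.

Closeness is symmetric, and by Lemma 4.1 each word is close to $B^{o(1)}$ others. So the close pairs contribute at most $B^{o(1)}D_N^0$. Altogether
$$\mathbb E\big(X_N(z)/D_N^0\big)\le B^{o(1)}.$$

Integrate this over $|a|\le K+1$, $B/2\le|b|\le3B$, and sum over $N\le K\log B$, omitting any $N$ with $D_N=0$. The resulting random variable has expectation at most $B^{1+o(1)}$. By Markov's inequality and Borel–Cantelli, it is almost surely at most $B^2$ for all large dyadic $B$.

Finally, $X_N$ is subharmonic, and $D_N(a)$ varies by a bounded factor on a disc of radius $1/N$. Hence $X_N(z)\le CN^2B^2D_N(a)$ throughout the stated range. Insert this in (4.2). ∎

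*Proof of Proposition 2.2.* Choose $r_2(-\beta)<\rho_1<\rho$ and an integer $K\ge\beta+1$ with $K\log(\rho/\rho_1)>5$. Let $B\le|b|\le2B$ with $B$ dyadic and large. Since $r_\infty\le r_2$, Lemma 3.2 with $q=1$ gives a fixed $m$ such that
$$V_1(\mathcal L_z^mg)\le\rho_1^mV_1(g)+CB\|g\|_1.$$
It also gives $\|\mathcal L_z^l\|_{BV}\le CB$ for $l<m$.

Iterate this, bounding the $L^1$ terms by Lemma 4.2 and $D_N(a)^{1/2}\le C\rho_1^N$. For $N\le N_0=\lfloor K\log B\rfloor$ we obtain
$$\|\mathcal L_z^N\|_{BV}\le C(N+1)B^3\rho_1^N\le B^4\rho_1^N .$$
By the choice of $K$, $\|\mathcal L_z^{N_0}\|_{BV}\le\rho^{N_0}$. Submultiplicativity gives the claim for all $N$. ∎

## 5. Growth of the Determinant $d(z,\zeta)$

In this section we prove Proposition 2.3. The method is a finite-dimensional form of the kneading determinants of Baladi and Ruelle [BR].

*Proof of (1).* List the admissible words of length $n$ as $v_1,\dots,v_P$, in the order of their cylinders. For each $\alpha$, the indices $i$ with $\alpha v_i$ admissible form an interval.

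For these $i$, let $v_{\pi_\alpha(i)}$ be the first $n$ letters of $\alpha v_i$, and let $e_\alpha(i)$ be the value of $Ge^{-z\tau}$ at a chosen point of $I_{\alpha v_i}$. For the remaining $i\in\{0,\dots,P\}$, put $e_\alpha(i)=0$ and extend $\pi_\alpha$ as a constant on either side. Define a matrix by
$$A_ng(i)=\sum_\alpha e_\alpha(i)\,g(\pi_\alpha(i)).$$
The trace of $A_n^N$ is a sum over the $N$-periodic sequences whose subwords of length $n+1$ are admissible. It is bounded by $C^N$, and it tends to $\sum_{N_o=N}G_oe^{-zT_o}$ as $n\to\infty$. So $\det(1-\zeta A_n)\to d(z,\zeta)$ for small $\zeta$. By Vitali's theorem it suffices to prove the bound for these determinants, uniformly in $n$.

Let $\nabla g(i)=g(i)-g(i-1)$, with $g(0)=0$. Then
$$\nabla A_ng(i)=\sum_\alpha e_\alpha(i)\big[g(\pi_\alpha(i))-g(\pi_\alpha(i-1))\big]+\sum_\alpha\nabla e_\alpha(i)\,g(\pi_\alpha(i-1)).$$
Write the two sums as $R\nabla g$ and $F\nabla g$, so that $A_n$ is conjugate to $R+F$.

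Suppose $\pi_\alpha(i)\ne\pi_\alpha(i-1)$. Then the bracket is $\pm\nabla g(j)$, where the common endpoint $y$ of $I_{v_{j-1}}$ and $I_{v_j}$ lies in $I_\alpha$, and $fy$ is the common endpoint of $I_{v_{i-1}}$ and $I_{v_i}$. Thus $j$ determines $(\alpha,i)$, and each column of $R$ has at most one nonzero entry.

If column $j$ of $R^l$ is nonzero, then $y$ lies inside an $l$-cylinder $I_w$, which forces $l<n$. The entry is, up to sign, a product of $l$ weights sampled within $\kappa^n$ of the orbit of $y$. So its modulus is at most $CE_w(a)$. It follows that $R$ is nilpotent, and that $\|(1-\zeta R)^{-1}\|_{\ell^1\to\ell^1}\le C$, locally uniformly in $|\zeta|r_\infty(a)<1$.

The entries of row $i$ of $F$ are bounded by $s_i=\sum_\alpha|\nabla e_\alpha(i)|$. The sample points are monotone in $i$, so $\sum_is_i\le C(1+|b|)$. The entries of row $i$ of $\zeta F(1-\zeta R)^{-1}$ are then bounded by $Cs_i$. Expanding in principal minors and using Hadamard's inequality,
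$$|\det(1-\zeta A_n)|=\big|\det\big(1-\zeta F(1-\zeta R)^{-1}\big)\big|\le\sum_{l\ge0}\frac{l^{l/2}}{l!}\big(C(1+|b|)\big)^l\le e^{C'(1+b^2)}.\qquad∎$$

*Proof of (2).* We use the theorem of Baladi and Keller [BK]. It concerns a piecewise monotone map with a generating partition and a piecewise continuous weight of bounded variation. Let $\vartheta$ be the exponential growth rate of the supremum of the $n$-fold products of the weight. The theorem says that the zeta function is meromorphic in $|\zeta|<1/\vartheta$, and that its poles there are exactly the reciprocals of eigenvalues of the transfer operator on $BV$. Identifying functions which agree almost everywhere does not change these eigenvalues [Ba, §3.2].

Apply this to $Ge^{-z\tau}$, set equal to zero outside $\bigcup I_\alpha$. Then $\vartheta=r_\infty(a)$. The reciprocal of the zeta function differs from $d$ only through the finitely many periodic orbits of $\Sigma$ which pass through an endpoint. Each gives a factor $1-\zeta^{N_o}G_oe^{-zT_o}$, which does not vanish in the disc. ∎

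*Proof of (3).* Carry out the construction in (1) for the weight $G^2e^{-2a\tau}$ and $z=0$. The matrices $A_n$ are now nonnegative. The entries of $A_n^N$ sum to at least $c_ne^{-CN\kappa^n}D_{N+n}(a)$, with $c_n>0$. By the Perron–Frobenius theorem, $\det(1-\zeta A_n)$ has a zero in $(0,e^{C\kappa^n}r_2(a)^{-2}]$.

These determinants converge locally uniformly on the larger disc $|\zeta|<r_\infty(a)^{-2}$. So the limit has a zero with $|\zeta|\le r_2(a)^{-2}$. The series for its logarithm therefore has radius of convergence at most $r_2(a)^{-2}$. ∎

## 6. Orbit Sums for a Random Roof

In this section we prove Proposition 2.4. As in Naud's lower bounds [Na], we average over frequencies against a positive definite kernel. The randomness lets us discard the low frequencies, however large $t/\log B$ is.

Put $B=e^{\eta t}$. Every $o$ that can contribute has $N_o\le K\log B$ for a fixed $K$. So $o$ defines a segment, and Section 4 applies. Write $o\sim o'$ if the traces are close. Let $m(b)=2(1-b/B)/B$, a probability density on $[0,B]$. Splitting $|Z_t|^2$ into close pairs and the rest gives
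$$\max_{\sqrt B\le b\le B}|Z_t(b)|^2\ge\int_{\sqrt B}^BY\,m\,db+U,$$
where
$$Y(b)=\sum_{o\sim o'}c_oc_{o'}\cos b(T_o-T_{o'}),\qquad U=\int_{\sqrt B}^B\sum_{o\not\sim o'}c_oc_{o'}e^{-ib(T_o-T_{o'})}\,m\,db .$$

We have $\int_0^B\cos(bT)\,m\,db=\big(\frac{\sin(BT/2)}{BT/2}\big)^2\ge0$, and so $\int_0^BYm\,db\ge\Delta_t$. Lemma 4.1 gives $|Y|\le B^{o(1)}\Delta_t$, and $[0,\sqrt B]$ has $m$-measure at most $2B^{-1/2}$. Hence, for large $t$ and every realisation,
$$\int_{\sqrt B}^BY\,m\,db\ge\tfrac12\Delta_t. \tag{6.1}$$

The number $U$ is real by symmetry. Its square is an integral over $b,b'\in[\sqrt B,B]$ of a sum, over $o_1\not\sim o_2$ and $o_3\not\sim o_4$, of terms $c_{o_1}c_{o_2}c_{o_3}c_{o_4}e^{-i\Theta}$. Here
$$\Theta=b(T_{o_1}-T_{o_2})+b'(T_{o_3}-T_{o_4}),\qquad\frac{\partial\Theta}{\partial\xi_{k,j}}=\epsilon_k\big[b(n_1-n_2)+b'(n_3-n_4)\big],$$
where $n_i\ge0$ is the sum of $\phi_{k,j}$ along $o_i$. There are $B^{O(1)}$ terms. Their amplitudes, and each derivative of these, are $O(B^{C})$ with $C$ fixed. So all the terms to which (4.1) applies contribute $O(B^{-p})$ for every $p$. Let $O_i$ be the trace of $o_i$. There are two cases.

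Suppose $O_1\cup O_3$ is not close to $O_2\cup O_4$. Then some $j$ has $n_1+n_3\ge1$ and $n_2=n_4=0$, or the reverse. Since $b,b'\ge\sqrt B$, estimate (4.1) applies.

Suppose instead that the two unions are close. Since $o_1\not\sim o_2$, we can choose $j$ with $|n_1-n_2|\ge1$. For each $b'$, estimate (4.1) applies outside an interval of $b$ of length $2B^{1/4}$. This interval has $m$-measure at most $4B^{-3/4}$. By Lemma 4.1, each pair $(o_1,o_3)$ is related in this way to $B^{o(1)}$ pairs $(o_2,o_4)$, and the relation is symmetric.

Let $\bar c_o$ be the supremum of $c_o$ over the variables of level $k$, and let $\bar\Delta_t=\sum\bar c_o^{\,2}$. We have shown that, for every $p$,
$$\mathbb E_kU^2\le B^{-3/4+o(1)}\big(\bar\Delta_t+B^{-p}\big)^2 .$$
By Chebyshev's inequality, $|U|>B^{-1/4}(\bar\Delta_t+B^{-p})$ has probability at most $B^{-1/4+o(1)}$. This is summable in $t$.

The variables of level $k$ move each $T_o$ by $o(1)$. Hence $\bar\Delta_t\le4(\Delta_{t-1}+\Delta_t+\Delta_{t+1})$, in both (i) and (ii). Together with (6.1), almost surely for large $t$,
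$$\max_{\sqrt B\le b\le B}|Z_t(b)|^2\ge\tfrac12\Delta_t-4B^{-1/4}\big(\Delta_{t-1}+\Delta_t+\Delta_{t+1}+B^{-p}\big).$$
There is nothing to prove if $\limsup t^{-1}\log\Delta_t=-\infty$. Otherwise take $p$ large, and let $t$ run along a sequence realising the limsup. The subtracted term is then exponentially smaller than $\Delta_t$. ∎

## 7. Finite Type Implies Partial Captivity

In this section we prove Proposition 2.6. With the extended branches, $x(\omega)$ and $S_\omega$ are defined and continuous on all of $\mathcal A^{\mathbb Z}$. Put $s(\omega)=S_\omega(x(\omega))$. For $v=\omega_{-j}\dots\omega_{-1}$,
$$S_\omega=\tau_v'+\psi_v'\cdot S_{\sigma^{-j}\omega}\circ\psi_v,\qquad s(\omega)=\tau'_v(x(\omega))+\psi_v'(x(\omega))\,s(\sigma^{-j}\omega). \tag{7.1}$$
Let $Y(\omega)=(\omega^+,s(\omega))$, and let $H(\nu)$ be the conditional entropy $H_\nu(\omega_{-1}\mid Y)$. Such fibre entropies are familiar from dimension theory [FH]. The first lemma is a version of the relative variational principle of Ledrappier and Walters [LW].

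**Lemma 7.1.** *If $\limsup n^{-1}\log\mathcal N_n>0$, then $H(\nu)>0$ for some ergodic $\nu$ on $\Sigma$.*

*Proof.* Let $x$, $y$ and a set $V$ of words realise $\mathcal N_n$. Choose one future coding $x$. For $w\in V$ let $\omega^w\in\mathcal A^{\mathbb Z}$ have this future, immediately preceded by $w$. For $0\le j<n$ let $v$ be the last $j$ letters of $w$, and put
$$Y_j^w=\Big((\sigma^{-j}\omega^w)^+,\ \frac{y-\tau_v'(x)}{\psi_v'(x)}\Big).$$
This depends only on $v$. By (7.1), its second coordinate is within $CJ_w/J_v\le C\kappa^{n-j}$ of $s(\sigma^{-j}\omega^w)$.

Take $w$ uniform in $V$. The chain rule gives
$$\log\mathcal N_n\le\sum_{j<n}H(\omega^w_{-j-1}\mid Y^w_j)\le n\,H(\omega^w_{-\mathbf j-1}\mid Y^w_{\mathbf j}),$$
where $\mathbf j$ is independent of $w$ and uniform in $\{0,\dots,n-1\}$.

Pass to a subsequence realising the limsup along which the law of $\sigma^{-\mathbf j}\omega^w$ converges. The limit $\nu$ is invariant and carried by $\Sigma$. The law of $(\omega^w_{-\mathbf j-1},Y^w_{\mathbf j})$ converges to that of $(\omega_{-1},Y)$ under $\nu$.

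The conditional entropy of a letter $\alpha$ given $Y$ is upper semicontinuous in the joint law, being the infimum of $\mathbb E(-\log p(\alpha\mid Y))$ over positive continuous probability kernels $p$. Hence $H(\nu)>0$. Since $\omega^+$ almost surely determines the ergodic component, $H(\nu)$ is the average of $H$ over the components. ∎

**Lemma 7.2.** *For a semiflow of finite type, $H(\nu)=0$ for every ergodic $\nu$.*

*Proof.* Suppose $H=H(\nu)>0$, and let $\nu_Y$ be the conditional measures given $Y$. By (7.1), knowing $Y$ and $\omega_{-j},\dots,\omega_{-1}$ is the same as knowing $Y\circ\sigma^{-j}$. The chain rule and Birkhoff's theorem therefore give
$$-\tfrac1n\log\nu_{Y(\omega)}[\omega_{-n}\dots\omega_{-1}]\to H\quad\text{almost surely}. \tag{7.2}$$
In particular, $\nu_Y$ almost surely has no atoms.

Choose $\omega$ with law $\nu$, and then $\omega'$ with law $\nu_{Y(\omega)}$. Then $\omega'$ also has law $\nu$. The function $D=S_\omega-S_{\omega'}$ vanishes at $x=x(\omega)=x(\omega')$. By finite type and the absence of atoms, it almost surely vanishes there to finite order. So there are $l\ge1$ and $c>0$ such that, with positive probability,
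$$D^{(l-1)}(x)=0,\qquad|D^{(l)}(x)|\ge c. \tag{7.3}$$

Put $h_0=h_\nu(\sigma)$ and $\chi_0=\int\log|f'|\,d\nu$, and fix $0<\varepsilon<H/8$. Let $w,w'$ be the last $n$ letters of the two pasts, and let $v$ be the first $n$ letters of the common future. By the Shannon–McMillan and Birkhoff theorems and (7.2), the following hold with probability tending to $1$:
$$\nu[w],\ \nu[w']\ge e^{-n(h_0+\varepsilon)},\qquad\nu[wv]\le e^{-2n(h_0-\varepsilon)},\qquad\nu_{Y}[w']\le e^{-n(H-\varepsilon)},$$
$$J_w,\ J_{w'}\le r:=e^{-n(\chi_0-\varepsilon)},\qquad J_v\ge re^{-2\varepsilon n}.$$
We bound the probability that these hold together with (7.3). Each triple $(w,w',v)$ contributes at most $e^{-2n(h_0-\varepsilon)-n(H-\varepsilon)}$. There are at most $e^{2n(h_0+\varepsilon)}$ pairs $(w,w')$.

Fix such a pair and put $D_*=\tau_w'-\tau_{w'}'$. By (7.1) and (3.1), $\|D-D_*\|_{C^l}\le Cr$ and $\|D_*\|_{C^{l+1}}\le C$. For large $n$, condition (7.3) places $x$ in the set
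$$\{|D_*^{(l-1)}|\le Cr,\ |D_*^{(l)}|\ge c/2\}.$$
Cut $\hat I$ into a bounded number of short pieces, so that $|D_*^{(l)}|\ge c/4$ on each piece which meets this set. Within each such piece the set lies in an interval of length $O(r)$. By Lemma 3.1, at most $Ce^{3\varepsilon n}$ words $v$ are possible.

The total probability is therefore at most $Ce^{-n(H-8\varepsilon)}$, which tends to zero. This contradicts the positive probability of (7.3). ∎

The two lemmas prove Proposition 2.6.

## 8. $1-\mathcal L_z$ is Invertible at High Frequency

In this section we prove Proposition 2.7. We interpolate between an $L^2$ orthogonality estimate in the spirit of [T1] and the trivial $L^\infty$ estimate.

We first choose the exponent. The expression
$$\bar\tau\big[\beta-(1-\theta)\chi+(1-2\theta)h\big]$$
is affine in $\theta\in[0,\frac12]$, and affine and upper semicontinuous in $\nu$. For each $\nu$, its minimum over $\theta$ is at most $-(\gamma_0-\beta)\inf\tau$. By the minimax theorem, some $\theta$ makes its supremum over $\nu$ negative. By continuity we may take $0<\theta<\frac12$. Put $q=1/\theta$ and
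$$\|g\|_{(b)}=\|g\|_q+|b|^{-\theta}V_q(g).$$

Write $E_w=E_w(-\beta)$. By the choice of $\theta$ and the variational principle, $\sum_{|w|=n}(E_wJ_w^{-\theta})^{1/(1-2\theta)}$ decays exponentially. Divide the words of length $n$ into $O(n^2)$ classes $W$, according to the integer parts of $\log E_w$ and $\log J_w$. For a class put $E=\max E_w$ and $J=\min J_w$. Then for some $\rho<1$,
$$\sum_WE\,(\mathcal N_n/J)^{\theta}(\#W)^{1-2\theta}\le C\rho^n,\qquad\sum_WE\,(\#W)^{1-\theta}\le C\rho^n. \tag{8.1}$$
The first bound uses $\mathcal N_n=e^{o(n)}$. The second uses $\#W\le e^{o(n)}/J$, from Lemma 3.1.

Let $\mathcal L_W$ be the part of $\mathcal L_z^n$ coming from $W$. Fix a smooth probability density supported in $[-1,1]$, and let $Q_R$ be convolution with its rescaling to width $1/(R|b|)$.

**Lemma 8.1.** *For $R\ge1$, $-\beta\le a\le1$ and $|b|\ge b_n$,*
$$\|\mathcal L_WQ_R\|_{L^q\to L^q}\le CE\,(R\mathcal N_n/J)^\theta(\#W)^{1-2\theta}.$$

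*Proof.* The norm on $L^\infty$ is at most $E\,\#W$. By the Riesz–Thorin theorem, it suffices to bound the norm on $L^2$ by $CE(R\mathcal N_n/J)^{1/2}$. Put $g_R=Q_Rg$, so that $\|g_R\|_2+(R|b|)^{-1}\|g_R'\|_2\le C\|g\|_2$.

Cut $I$ into open intervals $F$ of length at most $J$, so that each $K_w$ is a union of some of them, up to finitely many points. The intervals $\psi_wF$, for $w\in W$ and $F\subset K_w$, are disjoint. Enlarge each $F$ to $\tilde F$ so slightly that $|\tilde F|\le2J$ and no point lies in more than two of the $\psi_w\tilde F$. Choose smooth cutoffs $0\le\zeta_F\le1$, equal to $1$ on $F$ and supported in $\tilde F$.

Fix $F$ and a point $x_F\in F$. For $w\in W$ with $F\subset K_w$ put
$$u_w=\zeta_F\,|\psi_w'|\,e^{-z\tau_w}\,g_R\circ\psi_w,\qquad y_w=\tau_w'(x_F),\qquad m_w(\xi)=1+\frac{(\xi+by_w)^2}{(RJb)^2}.$$
On $\tilde F$ we have $|\tau'_w-y_w|\le CJ$. Once $J|b|\ge1+\max_F\|\zeta_F'\|_\infty$, it follows that
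$$|u_w'+iby_wu_w|\le CEJ\big(|b||g_R|+|g_R'|\big)\circ\psi_w\cdot1_{\tilde F}.$$
Plancherel's theorem and a change of variables give
$$\int m_w|\hat u_w|^2\le\frac{CE^2}J\int_{\psi_w\tilde F}\big(|g_R|^2+(Rb)^{-2}|g_R'|^2\big).$$

Any interval of length $2J$ contains at most $\mathcal N_n$ of the $y_w$. Hence $\sum_w1/m_w(\xi)\le CR\mathcal N_n$ for every $\xi$. By the Cauchy–Schwarz inequality,
$$\int_F|\mathcal L_Wg_R|^2\le\Big\|\sum_wu_w\Big\|_2^2\le CR\mathcal N_n\sum_w\int m_w|\hat u_w|^2 .$$
Summing over $F$ completes the proof. ∎

*Proof of Proposition 2.7.* By (3.2), $\|g-Q_Rg\|_q\le R^{-\theta}\|g\|_{(b)}$. Also
$$(Q_{2R}-Q_R)g=Q_{2R}(g-Q_Rg)-Q_R(g-Q_{2R}g).$$
So Lemma 8.1 and (8.1) bound the $L^q$ norms of $\mathcal L_z^nQ_1g$ and of each $\mathcal L_z^n(Q_{2R}-Q_R)g$ by $C\rho^n\|g\|_{(b)}$.

Sum over dyadic $R<2^{\ell n}$, where $\ell$ is a fixed large integer. The remainder $\mathcal L_z^n(g-Q_{2^{\ell n}}g)$ has norm at most $C^n2^{-\theta\ell n}\|g\|_{(b)}\le\rho^n\|g\|_{(b)}$. After increasing $\rho<1$ we obtain, for $|b|\ge b_n$,
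$$\|\mathcal L_z^ng\|_q\le C\rho^n\|g\|_{(b)}. \tag{8.2}$$
Lemma 3.2, Hölder's inequality in each class, (3.2) and (8.1) give
$$|b|^{-\theta}V_q(\mathcal L_z^ng)\le C\rho^n|b|^{-\theta}V_q(g)+C_n\|g\|_q. \tag{8.3}$$

Fix $\rho<\rho_1<1$ and $m$ with $C\rho^m\le\rho_1^m$. Iterate (8.3) with $n=m$, using (8.2) for the last term. This gives $\|\mathcal L_z^{jm}\|_{(b)}\le C'j\rho_1^{jm}$, with $C'$ independent of $j$, once $|b|$ is large in terms of $j$. Fix $j$ so that this is at most $\frac12$. The lower powers of $\mathcal L_z$ are bounded in $\|\cdot\|_{(b)}$, uniformly in large $|b|$. Hence, for $g\in BV$,
$$\|g\|_1\le\|g\|_{(b)}\le2\|(1-\mathcal L_z^{jm})g\|_{(b)}\le C\|(1-\mathcal L_z)g\|_{BV}. \tag{8.4}$$

So $1-\mathcal L_z$ is injective. Since $r_\infty(a)<1$, it is Fredholm of index zero, and therefore invertible. Finally write $g=\mathcal L_z^ng+\sum_{l<n}\mathcal L_z^l(1-\mathcal L_z)g$ for a fixed large $n$. Lemma 3.2 with $q=1$ gives
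$$V_1(g)\le\tfrac12V_1(g)+C|b|\big(\|g\|_1+\|(1-\mathcal L_z)g\|_{BV}\big).$$
Together with (8.4), this proves the proposition. ∎

## 9. The Bound $\gamma_0$ is Sharp

In this section we prove Theorem 4. The slow branches below use an alphabet of the kind for which Dyatlov and Jin [DJ] found little cancellation in open baker's maps. The other branches are restored by an argument modelled on Herman's subharmonicity method [He]. We need the following standard cluster expansion bound (compare [KP]).

**Lemma 9.1.** *Let $\alpha_1,\dots,\alpha_N$ be independent random variables. For each unordered pair $\{j,k\}$ let $u_{jk}$ be a complex function of $(\alpha_j,\alpha_k)$. If $\sum_{k\ne j}\|u_{jk}\|_\infty\le\frac1{24}$ for every $j$, then $|\mathbb E\prod_{j<k}(1+u_{jk})|\ge2^{-N}$.*

*Proof.* Let $Z(V)$ be the expectation of the product over pairs in $V$. We show by induction on $\#V$ that $|Z(V)/Z(V\setminus j)-1|\le\frac12$ for $j\in V$. Expand the product and single out the connected component of $j$:
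$$Z(V)=Z(V\setminus j)+\sum_\Gamma\mathbb E\Big(\prod_{e\in\Gamma}u_e\Big)Z(V\setminus\Gamma).$$
Here $\Gamma$ runs over connected graphs in $V$ which contain $j$ and have $p\ge1$ edges. By induction, $|Z(V\setminus\Gamma)|\le2^p|Z(V\setminus j)|$.

Each such graph is the image, bijective on edges, of one of at most $4^p$ rooted plane trees with $p$ edges, the root going to $j$. Summing over the labels leaf by leaf, the graphs with $p$ edges have total weight at most $(4/24)^p$. Finally $\sum_{p\ge1}(8/24)^p=\frac12$. ∎

**The family.** We may assume $3\varepsilon<\delta$, and it suffices to prove the theorem with $3\varepsilon$ in place of $\varepsilon$. Let $M$ be large, $L=\log M$ and $m=\lfloor M^\delta\rfloor$. For $0\le\alpha<M$ put
$$\psi_\alpha(x)=\frac{x+\alpha}M,\qquad\tau_\alpha(x)=c_\alpha+\frac{\alpha x}M .$$
Here $c_\alpha=c$ for the *slow* letters $\alpha<m$, and $c_\alpha=c'$ for the other, *fast*, letters. The parameters $(c,c')$ range over $\mathcal U=(L,L+1)\times(1,2)$.

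We have $S_\omega\equiv\sum_{j\ge1}\omega_{-j}M^{-j}$, and at most two pasts give the same value. So all these semiflows have finite type.

If $\nu$ gives the slow letters frequency $p$, then
$$\bar\tau\le pL+3,\qquad\chi=L/\bar\tau,\qquad h_\nu(\sigma)\le1+p\delta L+(1-p)L .$$
Hence $\chi\ge L/(L+3)$ and $\chi-h\ge1-\delta-4\chi/L$. The fixed point $0$ has $\chi<1$. So, uniformly on $\mathcal U$ as $M\to\infty$,
$$\lambda\to1,\qquad\gamma_0\ge1-\delta-o(1),\qquad\gamma_*\ge1-\tfrac\delta2-o(1).$$
Put $\beta=1-\delta+\varepsilon$. For large $M$ we have $\beta+\varepsilon<\lambda<1$. It remains to find parameters with infinitely many poles in $\Re z>-\beta-\varepsilon$.

Let $\mathcal L_z$ act on the Hardy space of the disc $|x|<2$. There it is of trace class and entire in $(z,c,c')$. By Lemma 2.1, each zero of $\det(1-\mathcal L_z)$ in $\Re z>-\lambda$ is a pole of $\mathcal P$. Let $\mathcal U_k$ be the set of parameters for which there is a zero with $\Re z>-\beta-\varepsilon$ and $\Im z>k$. This set is open by Hurwitz's theorem. By Baire's theorem it suffices to show that it is dense.

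Fix $(c,c')\in\mathcal U$, and put $b_n=2\pi M^n$ and $z_n=-\beta+ib_n$.

**The slow branches.** For a slow word $w=\alpha_1\dots\alpha_N$,
$$\tau_w(0)=Nc+\sum_{j<k}\alpha_j\alpha_kM^{-1-(k-j)}.$$
Put $1+u_{jk}=\exp(-z_n\alpha_j\alpha_kM^{-1-(k-j)})$. If $k-j<n$, the phase is a multiple of $2\pi$, so $u_{jk}=O(m^2M^{-1-(k-j)})$. If $k-j\ge n$, then $u_{jk}=O(m^2M^{n-1-(k-j)})$. Thus $\sum_k\|u_{jk}\|_\infty=O(m^2/M)$, uniformly in $n$ and $N$. This is small because $\delta<\frac12$.

Let $\mathcal S$ be the slow part of $\mathcal L_{z_n}$. Lemma 9.1, applied to uniformly distributed slow letters, gives
$$|\mathcal S^N1(0)|\ge\big(\tfrac12mM^{\beta-1}\big)^N\ge(M^\varepsilon/4)^N .$$

**The fast branches.** Let $\mathcal F$ be the fast part. Replacing $c'$ by $c'+t$, with $0\le t\le\pi/b_n$, turns $\mathcal L_{z_n}$ into $\mathcal S+\zeta\mathcal F$, where $\zeta=e^{-z_nt}$. These $\zeta$ form an arc in $|\zeta|\le2$ whose real parts cover $[-1,1]$.

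Any polynomial $p$ of degree at most $N$ satisfies $\max|p|\ge8^{-N}|p(0)|$ on this arc. Indeed, a root $r$ with $|r|\ge4$ has $|\zeta-r|\ge|r|/2$. If there are $l$ other roots, Chebyshev's extremal property gives a point of the arc where $\prod|\zeta-r|\ge\prod|\Re\zeta-\Re r|\ge2^{-l}\ge8^{-l}\prod|r|$.

Apply this to $p(\zeta)=(\mathcal S+\zeta\mathcal F)^N1(0)$ for every $N$. If the spectral radius were below $M^\varepsilon/32$ on the whole compact arc, the powers would be uniformly $O(\rho^N)$ for some $\rho<M^\varepsilon/32$, which is a contradiction. So for large $M$ there is a $t$ for which $\mathcal L_{z_n}$ has an eigenvalue $e^{\ell_n}$ with $\Re\ell_n\ge1$ and $|\Im\ell_n|\le\pi$. Fix this $t$.

**From an eigenvalue to a pole.** Consider the analytic curve
$$\Gamma=\{(z,\ell)\in\mathbb C^2:\det(1-e^{-\ell}\mathcal L_z)=0\}.$$
Take the supremum of an eigenfunction over $[0,1]$ and use $1\le\tau\le L+3$. This shows that, on $\Gamma$, we have $\Re\ell\le C_0:=2(L+3)$ when $-2\le\Re z\le1$, and $\Re\ell\le-1$ when $\Re z=1$.

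Choose $\eta>0$ with $\eta(\pi^2+4+C_0^2)<\varepsilon$, and $R>0$ with $\eta R^2=2$. Let $X$ be the region
$$-2\le\Re z\le1,\qquad|\Im z-b_n|\le R,\qquad|\Im\ell|\le R,\qquad\Re\ell\,\Im z\ge\Re z\,\Im\ell .$$
For large $n$ we have $\Re\ell>-\frac12$ on $X$. So $\Gamma\cap X$ is compact and misses $\Re z=1$. It also contains $(z_n,\ell_n)$.

By the maximum principle on $\Gamma$, the pluriharmonic function $\Re\big[z+\eta(z-ib_n)^2+\eta\ell^2\big]$ attains its maximum over $\Gamma\cap X$ at a point $(z,\ell)\in\partial X$. Comparing with the value at $(z_n,\ell_n)$ gives
$$\Re z>-\beta-\varepsilon+\eta\big((\Im z-b_n)^2+(\Im\ell)^2\big).$$
Since $\beta+\varepsilon<1$, this excludes $\Re z=-2$, $|\Im z-b_n|=R$ and $|\Im\ell|=R$. So the last inequality defining $X$ is an equality. That is, $\ell=sz$ with $s$ real and $|s|\le R/(b_n-R)$.

Thus $e^{-sz}\mathcal L_z$ has eigenvalue $1$, with $\Re z>-\beta-\varepsilon$ and $\Im z\ge b_n-R$. This is the operator for the parameters $(c+s,\,c'+t+s)$, which tend to $(c,c')$ as $n\to\infty$. Hence $\mathcal U_k$ is dense, and Theorem 4 follows. ∎
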